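\documentclass{amsart}
\usepackage[top=1in, bottom=1in, left=1.375in, right=1.375in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\om}{\omega}
\newcommand{\lam}{\lambda}
\newcommand{\pa}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\bW}{\overline{W}}
\DeclareMathOperator{\erfc}{erfc}

\title[Blowup for the dissipative gCLM equation]{Singularity Formation for the Dissipative Generalized Constantin--Lax--Majda Equation for All $0<a\le 1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
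We consider the generalized Constantin--Lax--Majda equation
\[
\om_t+au\om_x=u_x\om-\nu\Lambda^\gamma\om,\qquad u_x=H\om,\qquad \nu>0,
\]
on the real line, with odd initial data that are nonpositive for $x>0$ and have a finite first moment. For $\gamma=2$ and every $a\le1$ we determine exactly which of these solutions are global. If $0<a\le1$, every nonzero solution blows up in finite time, however small the data. This includes the viscous De Gregorio equation. If $a=0$, the solution blows up if and only if $\int_0^\infty x|\om_0|\,dx>6\pi\nu$. If $a<0$, every such solution is global. We also prove blowup from large smooth data for all $0<\gamma<2$ and $0\le a\le1$.
\end{abstract}

\maketitle

\section{Introduction}

The equation $\om_t=\om H\om$ of Constantin, Lax and Majda \cite{CLM} is a one-dimensional model of vortex stretching in three-dimensional incompressible flow. De Gregorio \cite{DG} added a convection term, and Okamoto, Sakajo and Wunsch \cite{OSW} gave this term an adjustable strength $a$. With dissipation, as in \cite{Wunsch}, the model reads
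\begin{equation}\label{eq:main}
\om_t+au\om_x=u_x\om-\nu\Lambda^\gamma\om,\qquad u_x=H\om .
\end{equation}
Here $H$ is the Hilbert transform, $\Lambda=(-\pa_{xx})^{1/2}$ and $0<\gamma\le2$. It is known as the generalized Constantin--Lax--Majda equation (gCLM), and $a=1$ is the De Gregorio equation.

We study \eqref{eq:main} on $\R$ for data in
\[
X=\{\om\in H^1(\R):\ \om\text{ is odd},\ \om\le0\text{ for }x>0,\ x\om\in L^1(\R)\},
\]
with $u$ odd. This symmetry and sign define ``class 3'' in \cite{Chen}. For $a>-1$ it is the only one of the three classes considered there in which blowup can occur.

\subsection{Previous works}
The inviscid equation is now well understood for $a\le1$. Blowup was proved for $a=0$ in \cite{CLM}, for $a<0$ in \cite{CCF,CC}, for small $a$ in \cite{EJ}, and for $a=1$ in \cite{CHH}. Huang, Qin, Wang and Wei \cite{HQWW} constructed self-similar profiles for all $a\le1$, and Huang and Li \cite{HL} showed that they are reached from $C_c^\infty$ data. On the circle, Hou, Qin and Song \cite{HQS} proved blowup for $0<a<1$ using the conserved measure $|\om|^{-a}dx$. On the line, the same authors \cite{HQS2} found a local branch of profiles along which blowup gives way to decay at $a=3/2$.

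With viscosity ($\gamma=2$, $\nu>0$) much less has been proved. Schochet \cite{Sch} found explicit singular solutions for $a=0$. Chen \cite[Theorem 1.1]{Chen} proved that there is $\delta>0$ such that, for $|a-\frac12|<\delta$, some $C_c^\infty$ data develop a self-similar singularity. He also proved global well-posedness for $a\le-1$. Further explicit solutions, for $a\in\{0,\frac12\}$ and special values of $\gamma$, are given in \cite{ALSS}. As far as we know, viscous blowup has not been proved for any other $a$.

Lushnikov, Siegel, Silantyev and Ambrose \cite{LSSA} recently studied the case $\gamma=2$ by numerics and matched asymptotics. They observe blowup for $0\le a\le1$ and none for $a<0$. For $0<a<0.386\ldots$ they find that viscosity enters the blowup at leading order. In that range one therefore does not expect a perturbation of the inviscid profiles to succeed.

\subsection{Scaling and the first moment}
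For $\gamma=2$, equation \eqref{eq:main} is invariant under $\om\mapsto\lam^2\om(\lam x,\lam^2t)$, and so is the first moment
\[
M_\infty(t)=\int_0^\infty x|\om(x,t)|\,dx,\qquad M_0=M_\infty(0).
\]
For solutions in $X$ we have (see Section \ref{sec:setup})
\begin{equation}\label{eq:moment}
\frac{d}{dt}M_\infty=\frac a2\,\|\om\|_{\dot H^{-1/2}}^2 .
\end{equation}
Thus the sign of $a$ decides whether this critical quantity increases or decreases.

\subsection{Main results}
Let $T^*$ be the maximal existence time. If $T^*<\infty$, then $\int_0^{T^*}\|\om\|_{L^\infty}dt=\infty$; see Appendix \ref{app:local}.

\begin{thm}[Finite time blowup for $0<a\le1$]\label{thm:blowup}
Let $\gamma=2$, $\nu>0$ and $0<a\le1$. For every nonzero $\om_0\in X$ we have $T^*<\infty$, and $M_\infty(t)\to\infty$ as $t\to T^*$.
\end{thm}

\begin{remark}
Compared with \cite[Theorem 1.1]{Chen}, a neighborhood of $a=\frac12$ is replaced by $(0,1]$, and special data are replaced by all nonzero data in $X$. Blowup of arbitrarily small data is analogous to the critical case of Fujita's theorem \cite{Fujita,Hay}. For $a=1$, Theorem \ref{thm:blowup} also covers data for which the inviscid solution is global by \cite{HQS2}. For those data the singularity is caused by the viscosity.
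\end{remark}

The restriction $a>0$ in Theorem \ref{thm:blowup} is sharp.

\begin{thm}[Global well-posedness and a critical moment for $a\le0$]\label{thm:global}
Let $\gamma=2$, $\nu>0$ and $\om_0\in X$. If $a<0$, then $T^*=\infty$. If $a=0$, then $T^*=\infty$ if and only if $M_0\le6\pi\nu$.
\end{thm}

\begin{remark}
The first assertion was known for $a\le-1$ \cite{Chen}. The second resembles the critical mass phenomenon for the Keller--Segel system \cite{JL}. The steady states $-24\nu bx/(x^2+b^2)^2$, $b>0$, which are the profiles of Schochet's singularity \cite{ALSS,LSSA}, have first moment exactly $6\pi\nu$. Theorems \ref{thm:blowup} and \ref{thm:global} together prove, for $a\le1$, the division between blowup and global existence observed in \cite{LSSA}.
\end{remark}

Blowup also occurs for every weaker dissipation.

\begin{thm}[Finite time blowup with fractional dissipation]\label{thm:frac}
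Let $0<\gamma<2$, $\nu>0$ and $0\le a\le1$. Let $\Omega\in X\cap C_c^\infty(\R)$ satisfy $\Omega'(0)<0$. For all sufficiently large $B$, the solution with $\om_0=B\Omega$ has $T^*<\infty$.
\end{thm}

\begin{remark}
Our proofs are by contradiction. Unlike \cite{Chen}, they do not identify a blowup profile. We also do not settle the range $a>1$, where our lower bounds near the origin (Proposition \ref{prop:origin} and Lemma \ref{lem:barrier}) break down. The simulations in \cite{LSSA} show no blowup there but are inconclusive for $1<a\lesssim1.3$, while \cite{HQS2} gives inviscid blowup for $a$ slightly below $3/2$.
\end{remark}

\subsection{Organization of the paper}
Theorems \ref{thm:blowup}, \ref{thm:global} and \ref{thm:frac} are proved in Sections \ref{sec:blowup}, \ref{sec:global} and \ref{sec:frac}. The Appendix contains the local theory, a maximum principle and two lemmas on the velocity.

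\medskip
\noindent\textbf{Notations.} Unless stated otherwise, the positive constants $c,C$ may depend on $a$ and on the solution, but not on $x$ or $t$. They may change from line to line, while numbered constants are fixed. We often omit the variable $t$.

\section{Finite time blowup for $0<a\le1$}\label{sec:blowup}

Without viscosity, $|\om|^{-a}dx$ is conserved along the flow, and H\"older's inequality turns this into a lower bound for $|\om|$. This is the mechanism of \cite{HQS}. With viscosity, $|\om|^{-a}$ is still a subsolution, but it is produced at the origin, where $\om$ vanishes. For $a=1$ it is not even integrable there. We bound this production by a quantity $\sigma(t)$, and then show that the same $\sigma$ forces $\int|\om|$ to grow faster.

\subsection{Formulation}\label{sec:setup}
Replacing $\om$ by $\nu^{-1}\om(x,t/\nu)$, we take $\nu=1$. The function $f=-\om$ is nonnegative for $x>0$ and satisfies
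\begin{equation}\label{eq:f}
f_t+a(uf)_x=(1+a)u_xf+f_{xx},\qquad u(x)=\frac1\pi\int_0^\infty\log\frac{x+y}{|x-y|}\,f(y)\,dy\ge0 .
\end{equation}
By the strong maximum principle and Hopf's lemma, $g=f/x$ is smooth, even and positive for $t>0$.

Test \eqref{eq:f} with $x$ times a cutoff and remove the cutoff. Since $\int_\R xfHf=\frac1{2\pi}(\int_\R f)^2=0$, we obtain $M_\infty'=a\int_0^\infty uf$. This is \eqref{eq:moment}, and it holds for every real $a$.

For the rest of this section, $0<a\le1$, $\om_0\neq0$, and \emph{we assume that $T^*=\infty$}. Define
\[
M(x)=\int_0^xyf\,dy,\qquad U(x)=\int_x^\infty\frac{f(z)}z\,dz,\qquad E(x)=\iint_{0<y<z<x}\frac yz\,f(y)f(z)\,dy\,dz .
\]
Directly from the definitions,
\begin{equation}\label{eq:E}
\int_0^xyfU\,dy=E(x)+M(x)U(x),\qquad E(x)\ge\frac{M(x)^2}{2x^2}.
\end{equation}
We use the operators
\[
\cL=\pa_t+au\pa_x-\pa_{xx},\qquad \cP=\cL+\frac2x\pa_x .
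\]
Multiply \eqref{eq:f} by $x$, integrate, and apply Lemma \ref{lem:gain} with $w(y)=y$. This gives
\begin{equation}\label{eq:N}
\cP M=N:=\int_0^x\big((1+a)yu_y+au\big)f\,dy\ \ge\ \frac a\pi E(x).
\end{equation}

\subsection{A lower bound near the origin}

\begin{prop}\label{prop:origin}
There are $\mu\in(0,\min(1,M_0))$ and $L\ge1$ with the following property. For $t\ge1$, define $\ell_0(t)$ by $M(\ell_0,t)=\mu/2$, and set $\ell_1(t)=L\sqrt t$. Then $\ell_0\le\ell_1$ and
\begin{equation}\label{eq:origin}
\int_0^xy^{2+a}f^{-a}\,dy\le Cx^3t^{3a/2}\qquad\text{for }x\le\ell_0(t).
\end{equation}
\end{prop}

\begin{proof}
Until the last paragraph of this proof, constants depend only on $a$.

\emph{Step 1: an evolution inequality.} Put $v=u/x$, $h=g^{-a}$, $\psi=\sqrt h$, and
\[
Y(x)=\int_0^xy^2h\,dy,\qquad D(x)=\int_0^xy^2\psi_y^2\,dy .
\]
Since $g_t+aug_x=(u_x-av)g+g_{xx}+\frac2xg_x$, we have
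\begin{equation}\label{eq:h}
h_t+auh_x=-a(u_x-av)h+h_{xx}+\frac2xh_x-\frac{4(1+a)}a\psi_x^2 .
\end{equation}
Multiply by $x^2$ and integrate. The terms containing $u_x$ cancel, and
\[
\cP Y=a(2+a)\int_0^xy^2vh\,dy-\frac{4(1+a)}aD .
\]
Write $v=v^{\rm in}+v^{\rm out}$, where the two parts are generated by $f$ on $(0,x)$ and on $(x,\infty)$. The function $y\mapsto\frac1y\log\frac{z+y}{z-y}$ increases on $(0,z)$. Hence $v^{\rm out}(y)\le v^{\rm out}(x)\le v(x)$ for $y\le x$. We estimate $v^{\rm in}$ by Lemma \ref{lem:vel}(a). Using $a\le1$, we obtain
\begin{equation}\label{eq:Y}
\cP Y\le3av(x)Y+C_1M\Big(D+\frac Y{x^2}\Big)-8D .
\end{equation}

\emph{Step 2: the barrier.} Let $\mu<\min(1,M_0,1/C_1)$. It will be reduced in Step 3. On the set $\{M<\mu\}$ define
\[
\theta=1-\frac M\mu,\qquad G=\e t^{-3/2},\qquad \Gamma=G\theta^3,\qquad \cB=x^3\Gamma^{-a}.
\]
We claim that $Y/\cB<1$ for $t\ge1$ if $\e$ is small.

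By \eqref{eq:moment}, $M_\infty(t)\ge M_0>\mu$. So $Y/\cB$, extended by zero, is continuous on $x\ge0$ and has bounded support, locally uniformly in $t$. The claim therefore holds at $t=1$ for small $\e$. Suppose that it first fails at $(x,t)$.

Near the origin, $Y/\cB=G^a\big(\frac13h(0)+\frac1{10}h_{xx}(0)x^2+O(x^3)\big)$. If $x=0$, then $h_{xx}(0)\le0$, and \eqref{eq:h} gives
\[
h_t(0)=-a(1-a)u_x(0)h(0)+3h_{xx}(0)\le0 .
\]
This is impossible because $G'<0$. Hence $x>0$, and at this point $Y=\cB$, $Y_x=\cB_x$ and $\cP Y\ge\cP\cB$.

From $Y_x=\cB_x\ge3\cB/x$ we get $g\le\Gamma$. H\"older's inequality gives
\begin{equation}\label{eq:holder}
(x^3/3)^{1+a}\le M^aY ,
\end{equation}
so $\Gamma x^3\le C\mu$. Using $\cP x^3=3avx^3$, \eqref{eq:N} and $M_x=x^2g$, we compute
\[
\frac{\cP\cB}{\cB}=\frac{3a}{2t}+3av+\frac{3aN}{\mu\theta}-\frac{18a\,xg}{\mu\theta}-\frac{3a(3a+1)x^4g^2}{\mu^2\theta^2}.
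\]
Since $g\le\Gamma$ and $x\le C(\mu/\Gamma)^{1/3}$, each of the last two terms has size at most $C(\Gamma/\mu)^{2/3}\theta^{-2}=C(G/\mu)^{2/3}$. Comparing with \eqref{eq:Y}, we find
\begin{equation}\label{eq:touch}
\frac{3a}{2t}+\frac{3aN}\mu+\frac{7D}Y\le C_1\frac M{x^2}+C\Big(\frac G\mu\Big)^{2/3}.
\end{equation}

\emph{Step 3: the term $M/x^2$.} If $M\le4^{1/a}\Gamma x^3$, then
\[
M/x^2=M^{1/3}(M/x^3)^{2/3}\le C(G/\mu)^{2/3}.
\]
Suppose instead that $M>4^{1/a}\Gamma x^3$. Let $r$ be the largest point of $[0,x]$ with $g(r)\ge M/x^3$. It exists because $\int_0^xy^2g\,dy=M$. Then $M(r)\ge\frac23M$, so $r>0$, and $N\ge cM^2/r^2$ by \eqref{eq:E} and \eqref{eq:N}. Moreover,
\[
\psi(r)^2\le\frac{Y}{4x^3},\qquad |\psi(y)-\psi(r)|^2\le D\Big(\frac1y+\frac1r\Big)\quad\text{for }0<y\le x .
\]
Integrating against $y^2dy$ gives $Y\le\frac16Y+\frac53Dx^3/r$, so $D/Y\ge r/(2x^3)$. By Young's inequality and $M\le\mu$,
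\[
\frac{3aN}\mu+\frac{7D}Y\ge c\Big(\frac{M^2}{\mu r^2}+\frac r{x^3}\Big)\ge\frac c{x^2}\Big(\frac{M^2}\mu\Big)^{1/3}\ge c\mu^{-2/3}\frac M{x^2}.
\]
We now fix $\mu$ so small that $c\mu^{-2/3}\ge C_1$. In both cases, \eqref{eq:touch} yields $\frac{3a}{2t}\le C(\e/\mu)^{2/3}t^{-1}$. This is false for small $\e$, and the claim follows.

For $x\le\ell_0$ we have $\theta\ge\frac12$, so the claim gives \eqref{eq:origin}. Finally, \eqref{eq:holder} at $x=\ell_0$ gives $\ell_0\le L\sqrt t$ for some $L\ge1$.
\end{proof}

\subsection{Estimate of the inverse moment}
Set $e(\ell)=E(2\ell)/\ell$, and define the continuous function
\[
\sigma(t)=\max_{\ell_0(t)\le\ell\le\ell_1(t)}\big(e(\ell)^{2/3}+U(2\ell)\big).
\]
For $\ell\ge\ell_0$, \eqref{eq:E} gives $e(\ell)\ge\mu^2/(8\ell^3)$. Therefore
\begin{equation}\label{eq:sigma}
\ell^{-2}\le Ce(\ell)^{2/3},\qquad e(\ell)^{2/3}+U(2\ell)\le C\int_0^{2\ell}yfU\,dy,\qquad \sigma(t)\ge\frac ct .
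\end{equation}

Next we introduce a front that moves with the flow. Put
\[
K=\frac{24\pi}{a\mu},\qquad \ell_2=K\ell_1,\qquad \kappa=\erfc(KL/2).
\]
Let $\phi$ be the bounded solution of $\cL\phi=0$ on $\R\times[1,\infty)$ with $\phi(x,1)=\erfc(x/2)$. Since $u$ is odd, $\phi(0,t)=1$. On $x\ge0$, the function $\erfc(x/(2\sqrt t))$ is a subsolution, because $u\ge0$. On bounded time intervals, $Ce^{Ct-x}$ is a supersolution. Hence
\begin{equation}\label{eq:phi}
0\le\phi\le1\ \text{ on }[0,\infty),\qquad \phi\ge\kappa\ \text{ on }[0,\ell_2(t)],\qquad \phi\to0\ \text{ as }x\to\infty ,
\end{equation}
where the convergence is locally uniform in $t$. For $x>0$ let
\[
F=(\phi-\kappa/4)_+^4\,f^{-a}.
\]
Where $F>0$, set $\alpha=\phi_x/(\phi-\kappa/4)$ and $\beta=af_x/f$. A direct computation gives
\[
F_t+a(uF)_x=F_{xx}-F\big(12\alpha^2-8\alpha\beta+(1+a^{-1})\beta^2\big).
\]
The quadratic form is at least $\frac12(4\alpha-\beta)^2=\frac12(F_x/F)^2$. Thus
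\begin{equation}\label{eq:F}
F_t+a(uF)_x\le F_{xx}-2\big((\sqrt F)_x\big)^2 .
\end{equation}

\begin{prop}\label{prop:Z}
There is a locally Lipschitz function $Z$ on $[1,\infty)$ such that
\[
\int_{\ell_1(t)}^\infty F\,dx\le Z(t),\qquad Z'(t)\le Ct^{\frac12+a}\sigma(t)\quad\text{for a.e. }t .
\]
\end{prop}

\begin{proof}
Let $w_\ell(y)=\min(1,y^4/\ell^4)$ and $J(\ell,t)=\int_0^\infty w_\ell F\,dy$. For $\ell\le\ell_0$, Proposition \ref{prop:origin} gives
\[
-\ell\pa_\ell J=4\int_0^\ell w_\ell F\,dy\le C\ell^{1-a}t^{3a/2}<\Sigma(t):=C_2t^{\frac12+a},
\]
provided $C_2$ is large. Define
\[
Z(t)=\max_{0<s\le1}\big(J(s\ell_1(t),t)+\Sigma(t)\log s\big).
\]
The choice $s=1$ gives the first inequality of the proposition.

Fix a maximizer $s$ and put $\ell=s\ell_1$. By the choice of $\Sigma$, we have $\ell_0\le\ell\le\ell_1$. In particular $Z$ is locally Lipschitz. Since $\ell_1$ and $\Sigma$ increase and $\pa_\ell J\le0$, we have $Z'\le\pa_tJ(\ell,t)$ wherever $Z'$ exists.

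By maximality, $J(r)-J(\ell)\le\Sigma\log(\ell/r)$ for $r\le\ell$. Letting $r\to\ell$ gives $\int_0^\ell w_\ell F\le\Sigma/4$. Integrating the same inequality against $2r\ell^{-2}dr$ over $(0,\ell)$ gives $2\int_0^\ell(y^2\ell^{-2}-w_\ell)F\le\Sigma/2$. Together these imply
\[
I:=\int_0^\ell\frac{y^2}{\ell^2}F\,dy\le\frac\Sigma2 .
\]

Let $\Psi=(w_\ell F)^{1/2}$. In the rest of this proof, norms are taken on $(0,\ell)$. We have
\[
\|\Psi\|_2^2\le I,\qquad \|\Psi/y\|_2^2=\frac I{\ell^2},\qquad \|\Psi_y\|_2^2\le2\int_0^\ell w_\ell\big((\sqrt F)_y\big)^2+\frac{8I}{\ell^2}.
\]
Test \eqref{eq:F} with $w_\ell$. There is no boundary term at $0$, since $F\sim y^{-a}$ there, and the corner of $w_\ell$ at $\ell$ contributes a negative term. We obtain
\[
\pa_tJ\le4a\int_0^\ell\frac uy\Psi^2\,dy+\frac{20I}{\ell^2}-\|\Psi_y\|_2^2 .
\]

Split $u=u_1+u_2$, where $u_1$ is generated by $f$ on $(0,2\ell)$. For $y\le\ell$ we have $u_2(y)/y\le CU(2\ell)$. Lemma \ref{lem:vel}(b) gives $\|u_1\|_2\le2\ell\,e(\ell)^{1/2}$. Since $\Psi(0)=0$, we have $\|\Psi\|_\infty^2\le2\|\Psi\|_2\|\Psi_y\|_2$. Therefore
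\[
4a\int_0^\ell\frac{u_1}y\Psi^2\le4\|u_1\|_2\|\Psi/y\|_2\|\Psi\|_\infty\le Ce(\ell)^{\frac12}\Sigma^{\frac34}\|\Psi_y\|_2^{\frac12}\le\|\Psi_y\|_2^2+C\Sigma\,e(\ell)^{\frac23}.
\]
Thus $\pa_tJ\le C\Sigma\big(e(\ell)^{2/3}+U(2\ell)+\ell^{-2}\big)$, which is at most $C\Sigma\sigma$ by \eqref{eq:sigma}.
\end{proof}

\subsection{Growth of the mass behind the front}
Let $\eta(s)=\frac32s-\frac12s^3$ for $0\le s\le1$, and $\eta(s)=1$ for $s\ge1$. This function is concave, and $\min(s,1)\le\eta\le1$. For $\lam>0$ set
\[
W_\lam(x)=\int_0^x\eta(y/\lam)f\,dy,\qquad Q_\lam(x)=\int_0^x\eta(y/\lam)fU\,dy .
\]
As a function of $\lam$, $W_\lam$ is nonincreasing and $\lam W_\lam$ is nondecreasing. For fixed $\lam$ and $x>\lam$, \eqref{eq:f} and Lemma \ref{lem:gain} give
\begin{equation}\label{eq:W}
\cL W_\lam\ge\frac a\pi Q_\lam-\frac{3M(\lam)}{\lam^3}.
\end{equation}
We also have
\begin{equation}\label{eq:Q}
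\lam Q_\lam(x)\ge\int_0^\lam yfU\,dy\ge E(\lam)\ge\frac{M(\lam)^2}{2\lam^2}\qquad\text{for }x\ge\lam .
\end{equation}

\begin{prop}\label{prop:A}
There is $c_1>0$ such that $A(t)=c_1\int_1^t\sigma$ satisfies
\[
\ell_2W_{\ell_2}\ge A\,(1-\phi/\kappa)\qquad\text{for }x\ge0,\ t\ge1 .
\]
Moreover, $A(t)\to\infty$ as $t\to\infty$, and $Z(t)\le Ct^{\frac12+a}A(t)$ for $t\ge2$.
\end{prop}

\begin{proof}
Take $\lam=\ell_2(t)$ and $x>\lam$. By \eqref{eq:Q}, \eqref{eq:E} and $M(\ell_1)\ge\mu/2$,
\[
\frac a{2\pi}\lam Q_\lam\ge\frac a{2\pi}\sqrt{E(\lam)E(\ell_1)}\ge\frac{a\mu K}{8\pi}\frac{M(\lam)}{\lam^2}=\frac{3M(\lam)}{\lam^2}.
\]
Since $\lam\ge2\ell_1$, \eqref{eq:sigma} and \eqref{eq:Q} also give $\lam Q_\lam\ge c\sigma$. As $\ell_2$ is increasing, \eqref{eq:W} yields $\cL(\ell_2W_{\ell_2})\ge c_1\sigma$ for $x>\ell_2$.

Let $\Theta=\ell_2W_{\ell_2}-A(1-\phi/\kappa)$. By \eqref{eq:phi}, $\Theta$ can be negative only for $x>\ell_2$, and there $\cL\Theta\ge0$. Lemma \ref{lem:mp} gives $\Theta\ge0$. The last two assertions follow from $\sigma\ge c/t$ and Proposition \ref{prop:Z}.
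\end{proof}

We need two more lower bounds for $Q_\lam$.

\begin{lem}\label{lem:Q}
Write $W=W_\lam$ and $Q=Q_\lam$.

\textup{(a)} If $R\ge2\lam$ and $\int_{R/2}^Rf^{-a}\le S$, then for all $x\ge0$,
\[
Q(x)\ge\tfrac14\min\big(W(x),W(R)\big)\,\big(W(R)/S\big)^{\frac1{1+a}}.
\]

\textup{(b)} If $x\ge2\ell_1$, then $\sigma\min(W(x),\lam^{-1})\le CQ(x)+\lam^{-3}$.
\end{lem}

\begin{proof}
(a) For $y\le R$ we have $U(y)\ge(W(R)-W(y))/R$. Integrating against $dW(y)$ gives $Q(x)\ge W(x)W(R)/(2R)$ for $x\le R$. For $x\ge R$ we use $Q(x)\ge Q(R)$. It remains to note that $(R/2)^{1+a}\le W(R)^aS$, by H\"older's inequality on $(R/2,R)$.

(b) Let $\ell$ attain the maximum defining $\sigma$. If $2\ell\le\lam$, then $Q(x)\ge c\sigma/\lam$ by \eqref{eq:sigma}.

Suppose that $2\ell>\lam$. Put $P=\int_{2\ell}^xf(z)z^{-1}dz$, so that $\sigma=e(\ell)^{2/3}+P+U(x)$. We have $\eta(y/\lam)\ge y/(2\ell)$ for $y\le2\ell$, and $\eta(y/\lam)=1\ge\lam/y$ for $y\ge2\ell$. Hence
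\[
Q(x)\ge\tfrac12e(\ell),\qquad Q(x)\ge\tfrac12\lam P^2,\qquad Q(x)\ge W(x)U(x).
\]
The assertion follows from Young's inequality in the form $(e(\ell)^{2/3}+P)/\lam\le e(\ell)+\frac12\lam P^2+\lam^{-3}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:blowup}}
Fix a large $T$ and rescale:
\[
f\mapsto Tf(\sqrt Tx,Tt),\quad \phi\mapsto\phi(\sqrt Tx,Tt),\quad \sigma\mapsto T\sigma(Tt),\quad Z\mapsto T^{-\frac12-a}Z(Tt).
\]
The equations, the definitions of $\ell_0,\ell_1,\ell_2,\sigma$, the bounds \eqref{eq:phi}, Proposition \ref{prop:Z} and Lemma \ref{lem:Q} all keep their form, with the same constants. Put $W_0=A(T)/(KL)$. In the new variables, Proposition \ref{prop:A} gives
\begin{equation}\label{eq:start}
W_{KL}(x,1)\ge W_0\big(1-\phi(x,1)/\kappa\big),\qquad Z(1)\le C_3W_0 .
\end{equation}
All constants are independent of $T$, while $W_0\to\infty$ as $T\to\infty$.

For a small constant $c_2$ to be chosen, let $\bW$ solve
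\begin{equation}\label{eq:ode}
\bW'=c_2\Big(\sigma\bW^{1/4}+\bW\,(\bW/W_0)^{1/8}\Big),\qquad\bW(1)=W_0 .
\end{equation}
Then $\bW$ blows up at some time $t_*\le T_1:=1+8/c_2$. Also $\int_1^t\sigma\le\frac4{3c_2}\bW^{3/4}$. So if $W_0$ is large in terms of $c_2$, Proposition \ref{prop:Z} gives
\begin{equation}\label{eq:Zbound}
Z\le C_3W_0+CT_1^{3/2}c_2^{-1}\bW^{3/4}\le(C_3+1)W_0^{1/4}\bW^{3/4}\qquad\text{on }[1,t_*).
\end{equation}

Set $\lam(t)=\bW^{-1/4}\le1$, $W=W_{\lam(t)}$ and $Q=Q_{\lam(t)}$. Since $\lam$ decreases, \eqref{eq:W} and \eqref{eq:Q} give
\begin{equation}\label{eq:W2}
\cL W\ge\frac a{2\pi}Q-C\lam^{-3}=\frac a{2\pi}Q-C\bW^{3/4}\qquad\text{for }x>\ell_2 .
\end{equation}
Let $R(t)$ be the first positive point where $\phi=\kappa/2$. Then $R>\ell_2\ge2\ell_1$, and $\int_{R/2}^Rf^{-a}\le CZ$.

Suppose that at some time
\begin{equation}\label{eq:boot}
W(R)\ge\bW/8 .
\end{equation}
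At any point $x>\ell_2$ with $W(x)\le\bW$, Lemma \ref{lem:Q} and \eqref{eq:Zbound} then give
\[
Q\ge cW(\bW/W_0)^{\frac1{4(1+a)}}\ge cW(\bW/W_0)^{1/8},\qquad \sigma W\bW^{-3/4}\le CQ+\bW^{3/4}.
\]
The constants here do not depend on $c_2$. By \eqref{eq:ode} and \eqref{eq:W2}, we can therefore fix $c_2$ so that at such points
\begin{equation}\label{eq:super}
\cL\big(W/\bW\big)\ge-C_4\bW^{-1/4}\ge-C_4W_0^{-1/4}.
\end{equation}

Take $T$ so large that \eqref{eq:Zbound} holds and $C_4W_0^{-1/4}T_1\le\frac14$. Let
\[
\Theta=\frac W{\bW}-1+\frac\phi\kappa+C_4W_0^{-1/4}(t-1).
\]
By \eqref{eq:start} and $\lam(1)\le KL$, we have $\Theta\ge0$ at $t=1$. As long as $\inf_x\Theta\ge-\frac18$, evaluating $\Theta$ at $R$ gives \eqref{eq:boot}. Wherever $\Theta<0$, we have $W<\bW$ and $x>\ell_2$, so $\cL\Theta\ge0$ by \eqref{eq:super}. Lemma \ref{lem:mp} then improves the bound to $\Theta\ge0$. Since $\inf_x\Theta$ is continuous in $t$, we conclude that $\Theta\ge0$ on $[1,t_*)$.

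It follows that $\|f(t)\|_{L^1}\ge W(R)\ge\bW/4\to\infty$ as $t\to t_*$. This contradicts $T^*=\infty$. The statement about $M_\infty$ is proved in Section \ref{sec:neg}. \qed

\section{Global well-posedness and a critical moment for $a\le0$}\label{sec:global}

We keep $\nu=1$, $f=-\om$ and the notation $M(x)$, and we assume $\om_0\ne0$. The $L^2$ identity and the boundedness of $H$ on $L^3$ give
\begin{equation}\label{eq:L2}
\frac12\frac d{dt}\|f\|_2^2+\|f_x\|_2^2=\Big(1+\frac a2\Big)\int_\R u_xf^2\,dx\le C\|f\|_3^3 .
\end{equation}
Since $\|f\|_\infty\le\|f\|_{H^1}$, a bound in $L^2(0,T^*;H^1)$ rules out $T^*<\infty$.

\subsection{The case $a<0$}\label{sec:neg}
By Sobolev embedding and interpolation,
\[
\|f\|_3^3\le C\|f\|_{\dot H^{1/6}}^3\le C\|f\|_{\dot H^{-1/2}}\|f\|_2\|f_x\|_2 .
\]
Hence, for every $a$,
\[
\frac d{dt}\|f\|_2^2+\|f_x\|_2^2\le C\|f\|_{\dot H^{-1/2}}^2\|f\|_2^2 .
\]
By Gronwall's inequality, $T^*<\infty$ forces $\int_0^{T^*}\|f\|_{\dot H^{-1/2}}^2dt=\infty$.

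If $a<0$, then \eqref{eq:moment} bounds this integral by $2M_0/|a|$, so $T^*=\infty$. If $a>0$ and $T^*<\infty$, then \eqref{eq:moment} gives $M_\infty(t)\to\infty$, as stated in Theorem \ref{thm:blowup}.

\subsection{The case $a=0$}
Now $M_\infty\equiv M_0$. For $\lam>0$ put
\[
q(x)=\frac{\lam^2}{\lam^2+x^2},\qquad m(\lam,t)=\int_0^\infty q\,xf\,dx .
\]
Symmetrizing the integral as in Lemma \ref{lem:gain}, we find
\begin{equation}\label{eq:tric}
\int_0^\infty xq\,u_xf\,dx=\frac1\pi\int_0^\infty\!\!\int_0^\infty\frac{yz\,(q(y)-q(z))}{z^2-y^2}f(y)f(z)\,dy\,dz=\frac{m^2}{\pi\lam^2}.
\end{equation}
Since $\lam^2(xq)_{xx}=x(2q^2-8q^3)$, it follows that
\begin{equation}\label{eq:m}
\lam^2m_t=\frac{m^2}\pi-\int_0^\infty p(q)\,xf\,dx,\qquad p(q)=8q^3-2q^2 .
\end{equation}
For $0\le q\le1$ we have
\begin{equation}\label{eq:p}
p(q)\le6q,\qquad p(q)\ge6-20(1-q),\qquad p(q)\ge6q-14q(1-q).
\end{equation}
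Indeed, the three differences are $2q(1-q)(4q+3)$, $(1-q)^2(8q+14)$ and $8q(1-q)^2$.

Suppose first that $M_0>6\pi$. Then $m(\lam,0)>6\pi$ for large $\lam$, and $\lam^2m_t\ge m(m/\pi-6)$. If the solution were global, $m$ would become unbounded. This contradicts $m\le M_0$.

Now let $M_0\le6\pi$, and suppose that $T^*<\infty$. The quantity $d(t)=M_0-m(1,t)$ is positive, and $m^2/\pi\le6M_0$. By \eqref{eq:m} and the second inequality in \eqref{eq:p}, $d'\ge-20d$. As $m$ increases with $\lam$, there is $\e\in(0,1)$ such that
\[
m(\lam,t)\le\pi(6-7\e)\qquad\text{for }\lam\le1,\ t<T^* .
\]

Consider the maximum of $\lam^{-\e}m$ over $0<\lam\le1$. It is attained, because $m\le\lam^2\int_0^\infty f/x\,dx$. At a maximum point $\lam<1$, the identity $\lam\pa_\lam q=2q(1-q)$ gives $\int_0^\infty q(1-q)xf\,dx=\e m/2$. By the third inequality in \eqref{eq:p},
\[
\lam^2m_t\le m\,(m/\pi-6+7\e)\le0
\]
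at that point. At $\lam=1$ we have $m\le6\pi$. So the maximum stays bounded on $[0,T^*)$, and $M(\lam,t)\le2m(\lam,t)\le C\lam^\e$ for $\lam\le1$.

Finally, $f(x)^2\le x\|f_x\|_2^2$ and $\|f\|_\infty^2\le2\|f\|_2\|f_x\|_2$. Therefore
\[
\int_0^\infty f^3\,dx\le C\lam^\e\|f_x\|_2^2+\frac{2M_0}\lam\|f\|_2\|f_x\|_2 .
\]
For small $\lam$, \eqref{eq:L2} now gives a bound in $L^2(0,T^*;H^1)$, which is a contradiction. Restoring $\nu$ completes the proof of Theorem \ref{thm:global}. \qed

\section{Finite time blowup with fractional dissipation}\label{sec:frac}

Let $0<\gamma<2$ and $f=-\om$. In this section constants may depend on $a,\gamma,\nu,\Omega$, but not on $B\ge1$.

The case $a=0$ is short. Let $w=x/(1+x^2)=\operatorname{Im}(1-ix)^{-1}$. Then $\Lambda^\gamma w$ is a constant multiple of $\operatorname{Im}(1-ix)^{-1-\gamma}$, so $|\Lambda^\gamma w|\le Cw$ for $x>0$. By \eqref{eq:tric}, $m=\int_0^\infty wf\,dx$ satisfies $m'\ge m^2/\pi-Cm$. Hence $T^*<\infty$ for large $B$.

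From now on $0<a\le1$, and we assume that $T^*=\infty$. After a dilation in $x$, which only changes $\nu$, we may assume that $-\Omega\ge c_0x$ on $[0,8]$ for some $c_0>0$. Write
\[
\nu\Lambda^\gamma f(x)=P.V.\int_\R k(x-y)\big(f(x)-f(y)\big)\,dy,\qquad k(y)=C_{\gamma,\nu}|y|^{-1-\gamma}.
\]
If $d$ is smooth and odd, $d\ge0$ on $(0,\infty)$, and $d(x)=0$ at some $x>0$, then
\begin{equation}\label{eq:jump}
-\nu\Lambda^\gamma d(x)=\int_0^\infty\big(k(x-y)-k(x+y)\big)d(y)\,dy ,
\end{equation}
and this kernel is positive. In particular, $f>0$ for $x,t>0$.

\subsection{A lower bound near the origin}
Here the nonlocal dissipation gives a pointwise bound, in the spirit of \cite{KNV}.

\begin{lem}\label{lem:barrier}
We have $f(x,t)\ge cx$ for $0\le x\le3$ and $0\le t\le1$.
\end{lem}

\begin{proof}
Let $\chi$ be smooth and odd. We require that $\chi/x$ be nonincreasing for $x>0$, equal to $1$ on $(0,3]$, positive on $(0,4)$ and zero on $[4,\infty)$. The function $\Lambda^\gamma\chi$ is smooth and odd, and it is negative at $x=4$ by \eqref{eq:jump}. Hence $\nu\Lambda^\gamma\chi<C\chi$ on $(0,4]$.

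Let $V[f]=u_x-au/x$, viewed as a linear operator of $f$. Its kernel is
\[
\frac1\pi\Big(\frac{2y}{y^2-x^2}-\frac ax\log\frac{x+y}{|x-y|}\Big).
\]
We have $\log\frac{x+y}{|x-y|}\le\frac{2xy}{|x^2-y^2|}$ and $a\le1$. So this kernel is nonnegative for $y>x$, and at least $-\frac{4y}{\pi x(x-y)}$ for $y<x$. On the other hand,
\begin{equation}\label{eq:kernel}
k(x-y)-k(x+y)\ge\frac yx\,k(x-y)\ge\frac{cy}{x(x-y)}\qquad\text{for }0<y<x\le4 .
\end{equation}

Put $G=\e e^{-C_5t}$ with $\e<\min(c_0,1)$, and let $d=f-G\chi$. Then $d/x>0$ on $[0,4]$ at $t=0$. Suppose that $d/x$ first vanishes at $(x,t)$ with $x\in[0,4]$. At that time $d\ge0$ on $(0,\infty)$.

If $x>0$, then $d_t\le0$ and $f_x=G\chi_x\le G\chi/x$ at this point. The equation gives
\[
d_t\ge G\big(C_5\chi+G\chi V[\chi]-\nu\Lambda^\gamma\chi\big)+\big(G\chi V[d]-\nu\Lambda^\gamma d\big).
\]
The first bracket is positive if $C_5$ is large. The second is nonnegative for small $\e$, by \eqref{eq:jump} and \eqref{eq:kernel}. This is a contradiction.

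If $x=0$, then $d_x(0)=0$ and $d_{xt}(0)\le0$. However, $-\nu(\Lambda^\gamma d)_x(0)=-2\int_0^\infty k'd\,dy\ge0$. So for large $C_5$,
\[
d_{xt}(0)\ge G\big(C_5+(1-a)u_x(0)-\nu(\Lambda^\gamma\chi)_x(0)\big)>0 ,
\]
which is again a contradiction. Thus $f\ge G\chi$ on $[0,4]$.
\end{proof}

\subsection{The inverse moment and the mass}
Split $k=k_0+k_1$ with $k_1=\min(k,k(\frac12))$. Let $\cA$ be the operator with kernel $k_0$, which is supported in $[-\frac12,\frac12]$. In this section $\cL=\pa_t+au\pa_x+\cA$. The kernel $k_1$ is integrable, even, and nonincreasing in $|y|$, so $k_1*f\ge0$ for $x>0$. Hence
\begin{equation}\label{eq:fsuper}
\cL f\ge(u_x-C)f\qquad\text{for }x>0 .
\end{equation}

Let $\phi_0$ be smooth and nonincreasing, with $\phi_0=1$ for $x\le7$ and $\phi_0=0$ for $x\ge8$. Solve $\cL\phi=0$ on $\R$ with $\phi(0)=\phi_0$. Then $\phi-\phi_0$ is continuous in time with values in every Sobolev space, and $0\le\phi\le1$. Since $u\phi_0'\le0$, comparison gives $\phi\ge\phi_0-Ct$. So there is $t_1\in(0,1]$, independent of $B$, such that $\phi\ge\frac12$ for $x\le7$ and $t\le t_1$. From now on $t\le t_1$.

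Set $F=(\phi-\frac18)_+^4f^{-a}$. This is a convex function of $(\phi,f)$, decreasing in $f$. As in \cite{CoCo}, convexity gives $\cA F\le F_\phi\cA\phi+F_f\cA f$ for $x>\frac12$. With \eqref{eq:fsuper}, we get $F_t+a(uF)_x+\cA F\le CF$ there.

Take a smooth $\zeta$ with $0\le\zeta\le1$, $\zeta=0$ for $x\le\frac32$ and $\zeta=1$ for $x\ge2$. Define
\[
Z(t)=\int\zeta F\,dx,\qquad \sigma(t)=\int_0^\infty\frac{yf}{1+y^2}\,dy .
\]
Both $\zeta'$ and $\cA\zeta$ are supported in $[1,3]$. By Lemma \ref{lem:barrier}, $F\le C$ there and $\sigma\ge c$. Also $\int_1^3u\,dx\le C\sigma$ and $Z(0)\le C$. Thus $Z'\le CZ+C\sigma$, and
\begin{equation}\label{eq:Zfrac}
Z(t)\le C\Big(1+\int_0^t\sigma\Big).
\end{equation}

Define $U$, $W=W_1$ and $Q=Q_1$ as in Section \ref{sec:blowup}, and extend $\eta$ as an odd function. For $x\ge2$ we claim that
\[
\int_0^x\eta\,\cA f\,dy=\cA W(x)+\int_0^{3/2}(\cA\eta)f\,dy .
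\]
Indeed, both sides have the same derivative in $x$. They have the same limit as $x\to\infty$, because $\cA$ is symmetric and $\cA\eta$ vanishes for $y\ge\frac32$. Moreover, $\cA\eta$ is bounded, and it is a multiple of $y$ on $[0,\frac12]$. Hence $\cA\eta\le C\eta$ for $y\ge0$. Now \eqref{eq:fsuper} and Lemma \ref{lem:gain} give
\begin{equation}\label{eq:Wfrac}
\cL W\ge\frac a\pi Q-CW\qquad\text{for }x\ge2 .
\end{equation}

Put $P=\int_0^x\frac{yf}{1+y^2}dy$, so that $\sigma\le P+U(x)$. From $\frac{\eta(y)}z\ge\frac y{1+y^2}\cdot\frac z{1+z^2}$ we get $Q\ge\frac12P^2$. Also $Q\ge WU(x)$. So for any number $\bW\ge\max(1,W(x))$,
\begin{equation}\label{eq:Qfrac}
\sigma W\bW^{-1/2}\le PW^{1/2}+WU(x)\le2Q+W .
\end{equation}

\subsection{Proof of Theorem \ref{thm:frac}}
Let $W_0=W(7,0)$, which is a positive multiple of $B$. Solve
\[
\bW'=\frac a{4\pi}\sigma\bW^{1/2}+\bW^{9/8},\qquad\bW(0)=W_0 .
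\]
For large $B$, we have $W_0\ge1$ and $\bW$ blows up at a time $t_*\le8W_0^{-1/8}<t_1$. By \eqref{eq:Zfrac}, $Z\le C\bW^{1/2}$ on $[0,t_*)$.

Let $\Theta=W/\bW-1+2\phi$, so that $\Theta\ge0$ at $t=0$. Let $R(t)>7$ be the first positive point where $\phi=\frac14$. Then $\int_{R/2}^Rf^{-a}\le CZ$.

As long as $\inf_x\Theta\ge-\frac18$, we have $W(R)\ge\frac38\bW$. Wherever $\Theta<0$, we have $x>7$ and $W<\bW$. Lemma \ref{lem:Q}(a), whose proof does not use the equation, gives $Q\ge cW\bW^{1/4}$ at such points. With \eqref{eq:Wfrac} and \eqref{eq:Qfrac}, we obtain, for large $B$,
\[
\cL W\ge\Big(\frac a{4\pi}\sigma\bW^{-1/2}+c\bW^{1/4}-C\Big)W\ge\frac{\bW'}{\bW}W .
\]
That is, $\cL\Theta\ge0$ wherever $\Theta<0$. By Lemma \ref{lem:mp} and continuity in time, $\Theta\ge0$ on $[0,t_*)$. Hence $\|f(t)\|_{L^1}\ge\bW/2\to\infty$ as $t\to t_*$, which contradicts $T^*=\infty$. \qed

\appendix
\section{Auxiliary results}

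\subsection{Local theory and a maximum principle}\label{app:local}
We use the following standard facts; compare \cite{OSW,Wunsch,Chen}.

For $\gamma=2$ and $\om_0\in X$, there is a unique maximal solution. It is continuous in time with values in $H^1\cap L^1((1+|x|)dx)$, and it lies in every Sobolev space for $t>0$. For $\gamma<2$ and $\om_0\in X\cap C_c^\infty$, there is a unique maximal solution, continuous in time with values in $L^1\cap H^s$ for every $s$. In both cases oddness and the sign are preserved, and $\|u\|_\infty\le C(\|\om\|_1+\|\om\|_2)$.

All these norms obey Gronwall estimates with rate $C(1+\|\om\|_\infty+\|u_x\|_\infty)$. The logarithmic inequality for $H$ then gives the Beale--Kato--Majda criterion \cite{BKM}: if $T^*<\infty$, then $\int_0^{T^*}\|\om\|_\infty dt=\infty$.

\begin{lem}\label{lem:mp}
Let $\cL$ be the operator of Section \ref{sec:blowup} or of Section \ref{sec:frac}. Let $\Theta$ be bounded and continuous on $[0,\infty)\times[t_0,t_1]$, with $\Theta(\cdot,t_0)\ge0$. Suppose that every point where $\Theta<0$ satisfies $x>1$, that $\Theta$ is $C^1$ in $t$ and $C^2$ in $x$ near it, and that $\cL\Theta\ge0$ there. Then $\Theta\ge0$.
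\end{lem}

\begin{proof}
Otherwise, for small $\e>0$, the function $\Theta+\e(x+t-t_0)$ attains a negative minimum at a point with $t>t_0$ and $\Theta<0$. At that point $\cL$ of this function is nonpositive. But $\cL\Theta\ge0$ and $\cL(x+t)=1+au>0$.
\end{proof}

\subsection{Estimates of the velocity}
Let $f$ be smooth, odd, integrable and nonnegative for $x>0$. Define $u$ by the integral in \eqref{eq:f}, and $M,U,E$ as in Section \ref{sec:setup}. Then
\[
u_y(y)=\frac1\pi P.V.\int_0^\infty\frac{2z}{z^2-y^2}f(z)\,dz .
\]

\begin{lem}\label{lem:gain}
Let $a\ge0$. Let $w\in C^1[0,\infty)$ be concave and nondecreasing, with $w(0)=0$. Then
\[
\int_0^x\big((1+a)wu_y+aw'u\big)f\,dy\ge\frac a\pi\int_0^xwfU\,dy .
\]
\end{lem}

\begin{proof}
Symmetrizing over $(0,x)^2$ gives
\[
\pi\int_0^xwu_yf=\iint_{y<z<x}\frac{2(zw(y)-yw(z))}{z^2-y^2}f(y)f(z)+\iint_{y<x<z}\frac{2zw(y)}{z^2-y^2}f(y)f(z).
\]
By concavity, $zw(y)-yw(z)\ge(z-y)(w(y)-yw'(y))\ge0$ for $y<z$. So both kernels are at least $(w(y)-yw'(y))/z$, and
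\[
\pi\int_0^xwu_yf\,dy\ge\int_0^x(w-yw')fU\,dy .
\]
Also $\pi u(y)\ge2yU(y)$, because $\log\frac{z+y}{z-y}\ge2y/z$ for $z>y$. Combining the two bounds proves the lemma.
\end{proof}

\begin{lem}\label{lem:vel}
Let $u^{(x)}$ be the velocity generated by the restriction of $f$ to $(-x,x)$.

\textup{(a)} For $\psi\in C^1[0,x]$,
\[
\int_0^xy\,u^{(x)}\psi^2\,dy\le CM(x)\int_0^xy^2\big(\psi_y^2+x^{-2}\psi^2\big)\,dy ,
\]
where $C$ is an absolute constant.

\textup{(b)} $\int_0^\infty(u^{(x)})^2\,dy\le2xE(x)$.
\end{lem}

\begin{proof}
(a) Fix $\xi_0\in\R^3$ with $|\xi_0|=z\le x$. The mean of $|\xi-\xi_0|^{-2}$ over the sphere $|\xi|=y$ is $\frac1{2yz}\log\frac{y+z}{|y-z|}$. Apply Hardy's inequality in $\R^3$ to an $H^1$ extension of $\psi(|\xi|)$ from the ball $|\xi|<x$. This gives
\[
\int_0^xy\log\frac{y+z}{|y-z|}\,\psi^2dy=\frac z{2\pi}\int_{|\xi|<x}\frac{\psi(|\xi|)^2}{|\xi-\xi_0|^2}\,d\xi\le Cz\int_0^xy^2(\psi_y^2+x^{-2}\psi^2)\,dy .
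\]
Multiply by $f(z)/\pi$ and integrate over $0<z<x$.

(b) The Hilbert transform is an isometry of $L^2$. So $u^{(x)}$ has the same $L^2$ norm as the primitive $\mathbf 1_{|y|<x}\int_{|y|}^xf$. Therefore
\[
\int_0^\infty(u^{(x)})^2dy=2\iint_{0<y<z<x}y\,f(y)f(z)\,dy\,dz\le2xE(x).\qedhere
\]
\end{proof}

\end{document}
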